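\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Non-algebraic area-minimizing hypercones]{On non-algebraic area-minimizing hypercones and a resonant connection problem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Euclidean space of sufficiently large odd dimension contains an area-minimizing hypercone, smooth away from its vertex, on which no nonzero polynomial vanishes. Hsiang asked in 1967 whether closed minimal hypersurfaces of spheres are algebraic. The answer is therefore negative even for embedded hypersurfaces whose cones minimize area. We treat the inverse of the dimension as a singular parameter and obtain the cone as a secondary connection near a resonance of the Weber equation, evaluating the Melnikov function in closed form by Kristiansen's method for the folded node. We then continue the connection into the complex plane. In dimension $N$ it reaches the quadric at infinity with at least $cN^2$ different limits, whereas an algebraic solution can have only $\mathcal O(N)$ such limits.
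\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The singularities of area-minimizing hypersurfaces are modelled on area-minimizing hypercones $\mathbf C\subset\R^N$. When the vertex is the only singular point, the link $\Sigma=\mathbf C\cap S^{N-1}$ is a closed embedded minimal hypersurface of the sphere. The classical examples are the Simons cone \cite{BDG} and the hypercones in \cite{Lawson,FK,Lawlor}. Their links are isoparametric. By \cite{Munzner}, they are therefore \emph{algebraic}, by which we mean that some nonzero polynomial vanishes on $\mathbf C$.

Hsiang \cite{Hsiang67} asked whether every closed minimal hypersurface of a sphere is algebraic. For immersions, the question can be tested on the rotational examples of \cite{Otsuki,HL}, which are given by quadratures. We are concerned with embedded hypersurfaces, and above all with links of minimizing cones. Many non-isoparametric embedded examples are now known, see e.g. \cite{Hsiang83,HS,CS,LW,FT,QWZ}. Recently, Cui \cite{Cui} showed that the cones over a list of the Hsiang--Sterling hyperspheres minimize area, and Zhang \cite{Zhang} obtained further families of minimizing hypercones. These are the results closest to ours. However, the examples are not explicit, and we know of no proof that any of them is non-algebraic. The difficulty is that no bound on the degree is available, so an approximation on the real domain cannot decide the matter.

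In this paper, we construct minimizing hypercones and prove that they are not algebraic. The construction uses the key idea of Kristiansen's work on the folded node \cite{Kristiansen}, which builds on \cite{W02,W05}. There, the variational equation along a known connection is a Weber equation. At a resonance it has a Hermite polynomial as a solution. Reversibility reduces the Melnikov function to integrals over a half-line, and the product rule for Hermite polynomials evaluates them exactly. Our problem has no continuous parameter. Instead, a large dimension places it at distance $\mathcal O(1/N)$ from a resonance, and the Melnikov function has a nontrivial root. Knowing this root gives enough control to follow the solution through many sheets of its Riemann surface.

We also use the equivariant reduction of Hsiang and Lawson \cite{HL}, the calibrations of Lawlor \cite{Lawlor}, and the logarithmic obstruction of Graham and Witten \cite{GW}. Continuation along complex paths on which a fast variable contracts is standard for canards \cite{BFSW}, and the detection of branching by residues is familiar from the theory of non-integrability \cite{Ziglin}. Polynomial Jacobi fields were used to smooth the link of a cylindrical cone in \cite{Szekelyhidi}. The counting argument of Section~\ref{sec:complex} appears to be new.

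\subsection{Invariant minimal cones: Further background}\label{sec:background}
Every large odd $N$ can be written as
\[
N=2l+k+1,\qquad m:=2l-2,\qquad k=m+j,\qquad j\in\{0,2\}.
\]
We put $\e=1/m$ and write points of $\R^N$ as $(X,Y)\in\C^l\oplus\R^{k+1}$. The functions
\[
z=\frac{|Y|^2}{|X|^2},\qquad q=\frac{|X_1^2+\dots+X_l^2|^2}{|X|^4}
\]
are invariant under dilations and under $G=U(1)\times SO(l)\times SO(k+1)$.

We recall the standard description of this action, see \cite{HL}. Every orbit meets the three-dimensional space of points $(a_1e_1+ia_2e_2,a_3e_1)$, $a\in\R^3$, and does so orthogonally. On the unit sphere $S^2$ of this space we use the coordinates
\[
a=\Big(\frac{\cos\theta}{\cosh s},\frac{\sin\theta}{\cosh s},\tanh s\Big),\qquad z=\sinh^2s,\qquad q=\cos^22\theta.
\]
The metric is $(ds^2+d\theta^2)/\cosh^2s$, and $\{s\ge0,\ 0\le\theta\le\pi/4\}$ is a fundamental domain. A curve $\Gamma$ in this domain, with unit normal $n$, generates a $G$-invariant hypersurface of $S^{N-1}$. Its principal curvatures are the geodesic curvature $\kappa$ of $\Gamma$ and the numbers $-\partial_n\log\lambda$, where
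\begin{equation}\label{roots}
\lambda=a_1-a_2,\ a_1+a_2,\ a_1,\ a_2,\ a_3,\quad\text{with multiplicities}\quad 1,\ 1,\ l-2,\ l-2,\ k.
\end{equation}
For a graph $\theta(s)$, the hypersurface is minimal if and only if
\[
\theta_{ss}=(1+\theta_s^2)(U\theta_s-V),
\]
where $U=(m+k+1)\tanh s-k\coth s$ and $V=2\tan2\theta-2(l-2)\cot2\theta$. We have
\begin{gather*}
q_\theta^2=16q(1-q),\qquad q_{\theta\theta}=8(1-2q),\qquad Vq_\theta=4mq-8,\\
z_s^2=4z(1+z),\qquad z_{ss}=2+4z,\qquad Uz_s=2(m+1)z-2k.
\end{gather*}
With $'=d/dz$, this gives the \emph{profile equation}
\begin{equation}\label{profile}
\begin{gathered}
2z(1+z)q''+(1+2z)q'-B=\frac{z(1+z)q'^2}{q(1-q)}\Big(1-2q+\frac B4\Big),\\
B:=((m+1)z-k)q'-2mq+4.
\end{gathered}
\end{equation}
The constant solution $q=2\e$ is the product of an isoparametric cone with $\R^{k+1}$. It plays the role of the weak canard in \cite{Kristiansen}.

\subsection{Main result}

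\begin{theorem}\label{main}
For every sufficiently large odd $N$ there is a closed, connected, embedded, $G$-invariant minimal hypersurface $\Sigma\subset S^{N-1}$ whose cone $\mathbf C$ has the following properties:
\begin{enumerate}
\item $\mathbf C$ is area-minimizing as an integral current.
\item No nonzero polynomial vanishes on $\mathbf C$. More generally, no nonzero germ of a real analytic function at the vertex vanishes on $\mathbf C$.
\end{enumerate}
As $N\to\infty$, we have uniformly on $\Sigma$
\begin{equation}\label{quartic}
N|X_1^2+\dots+X_l^2|^2=(1+o(1))\big(4|X|^4+3(|X|^2-|Y|^2)^2\big).
\end{equation}
\end{theorem}

The cylinder $\mathbf C\times\R$ inherits (1) and (2). Hence non-algebraic minimizing hypercones exist in all large dimensions, although in even dimensions our examples have a line of singular points.

\subsection{Overview}
In Section~\ref{sec:melnikov} we construct the required solution of \eqref{profile}, see Theorem~\ref{connection}. We prove item (1) of Theorem~\ref{main} in Section~\ref{sec:min} and item (2) in Section~\ref{sec:complex}. Section~\ref{sec:conclusion} lists what is left open. The appendices contain the facts we need about the Weber equation and about calibrations. Throughout, $\e$ is sufficiently small, $c$ and $C$ denote positive constants independent of $\e$, and $o(1)$ refers to $\e\to0$.

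\section{A Melnikov theory for the profile equation}\label{sec:melnikov}

We introduce
\[
q=2\e(1+\eta),\qquad x=z-1,\qquad b=x\eta'-2\eta.
\]
Then $B=2b+2\e(z-j)\eta'$, and \eqref{profile} becomes $\mathcal L\eta=\mathcal N$, where
\begin{equation}\label{LN}
\begin{split}
\mathcal L\eta&:=2z(1+z)\eta''+(1+j+z)\eta'-m(x\eta'-2\eta),\\
\mathcal N&:=\frac{z(1+z)\eta'^2}{(1+\eta)(1-q)}\Big(1-2q+\frac b2+\frac\e2(z-j)\eta'\Big).
\end{split}
\end{equation}
The formal limit $m\to\infty$ is $b=0$, whose solutions are the multiples of $x^2$. For $x\ne0$ we therefore use $v:=\eta/x^2$ as a variable. Since $\eta'=2vx+b/x$ and $b'=x\eta''-\eta'$, we obtain the slow-fast system
\begin{equation}\label{vb}
\begin{gathered}
v'=\frac b{x^3},\qquad 2z(1+z)b'=x(mb-R),\\
R:=\Big(1+j+z+\frac{2z(1+z)}x\Big)\eta'-\mathcal N.
\end{gathered}
\end{equation}
Near $q=1$ we use the second equation in the form
\begin{equation}\label{bE}
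2z(1+z)(1-q)b'=x(mEb-S),
\end{equation}
where
\begin{align*}
E&:=1-q+\frac{\e z(1+z)\eta'^2}{2(1+\eta)}=1-q+\frac{z(1+z)q'^2}{4q},\\
S&:=(1-q)\Big(1+j+z+\frac{2z(1+z)}x\Big)\eta'-\frac{z(1+z)\eta'^2}{1+\eta}\Big(1-2q+\frac\e2(z-j)\eta'\Big).
\end{align*}
We look for a connection from the singular line $z=0$ to the singular line $q=1$.

\subsection{Two families of regular solutions}
Let $I=[\frac12,1]$.

\begin{lemma}\label{regular}
For $v_-,v_+\in I$, define $z_1>1$ by $2\e(1+v_+(z_1-1)^2)=1$. Then $\mathcal L\eta=\mathcal N$ has a solution $\eta_-$, analytic near $0$, with
\[
\eta_-(0)=v_-,\qquad \eta_-'(0)=-\frac{2mv_-}{k+1},
\]
and a solution $\eta_+$, analytic near $z_1$, for which
\[
q(z_1)=1,\qquad q'(z_1)=\frac{2m}{(m+1)z_1-k}.
\]
These solutions depend continuously on $v_-$ and $v_+$, respectively.
\end{lemma}
\begin{proof}
We use the classical Briot--Bouquet theorem. Suppose that $\Phi$ is analytic, that $\Phi(0,Z_0)=0$, and that no eigenvalue of $\partial_Z\Phi(0,Z_0)$ is a positive integer. Then $\tau\,dZ/d\tau=\Phi(\tau,Z)$ has a unique analytic solution with $Z(0)=Z_0$, and it depends analytically on parameters.

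At $z=0$ take $\tau=z$ and $Z=(q,q')$. Then $zq''=\frac12(B-q')+\mathcal O(z)$, and the eigenvalues are $0$ and $-(k+1)/2$. At $z_1$ take $\tau=1-q$ and $Z=(z,q')$. Then
\[
\tau\frac{dz}{d\tau}=-\frac\tau{q'},\qquad \tau\frac{dq'}{d\tau}=-\frac18q'(B-4)+\mathcal O(\tau),
\]
and the eigenvalues are $0$ and $-m/4$. In both cases the stated derivative makes $\Phi(0,Z_0)$ vanish.
\end{proof}

\begin{lemma}\label{outer}
There are constants $L$ and $T$ such that, for all $v_\pm\in I$, the solution $\eta_-$ extends to $[0,1-2T\sqrt\e]$ and $\eta_+$ extends to $[1+2T\sqrt\e,z_1]$. On these intervals $\frac14\le\eta'/x\le\frac{17}4$, $c\le E\le C$, and
\begin{equation}\label{outerest}
|b|\le L\e(1+z)^2,\qquad |v-v_\pm|\le C\big(\e x^{-2}+\e\log\e^{-1}\big).
\end{equation}
\end{lemma}
\begin{proof}
Consider the region
\begin{equation}\label{region}
z\ge0,\qquad x\neq0,\qquad q\le1,\qquad \tfrac14\le v\le2,\qquad |b|\le\tfrac14x^2.
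\end{equation}
Here $\frac14\le\eta'/x\le\frac{17}4$. Moreover, $1+\eta$ is comparable to $(1+z)^2$, so $q$ is comparable to $\e(1+z)^2$ and $1+z\le C\e^{-1/2}$. It follows that $E\le C$ and $|S|\le C_0(1+z)^2$. If $q\le\frac12$ then $E\ge\frac12$. If $q\ge\frac12$ then $z$ is large and the last term of $E$ is comparable to $q$. Thus $E\ge c_0$ in \eqref{region}. Fix $L\ge\max(7,2C_0/c_0)$.

At $z=0$ we have $v=v_-$ and $|b|=2(1+j)v_-/(k+1)\le6\e$. At $z_1$ we have $v=v_+$ and $B=4$. The latter gives $b=1+o(1)$, while $\e(1+z_1)^2\ge\frac12$. So both solutions start in \eqref{region}, with $|b|<L\e(1+z)^2$.

Suppose that $|b|=L\e(1+z)^2$ at a point of \eqref{region} with $z>0$, $q<1$ and $|x|\ge\sqrt\e$. Then $mEb-S$ has the sign of $b$, and its modulus is at least $\frac12c_0L(1+z)^2$. If $x<0$, \eqref{bE} gives $|b|'<0$. If $x>0$, it gives
\[
|b|'\ge\frac{c_0Lx(1+z)}{4z}>2L\e(1+z).
\]
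In neither case can equality be reached as $z$ moves towards $1$.

Hence the bound on $b$ persists while the solution remains in \eqref{region}. Integrating $|v'|\le C\e(|x|^{-3}+|x|^{-1})$ gives the bound on $v$. For $T$ large and $|x|\ge2T\sqrt\e$, these two bounds make the conditions on $v$ and $b$ in \eqref{region} strict. Also, $q$ decreases as $z$ moves towards $1$. So the solutions cannot leave \eqref{region} on the stated intervals.
\end{proof}

To reach the turning point $z=1$, we set
\[
z=1+2\sqrt\e\,t,\qquad \eta_\pm=4\e\,y_\pm(t).
\]
On compact sets of $(t,y,\dot y)$, the equation $\mathcal L\eta=\mathcal N$ is then a regular $\mathcal O(\sqrt\e)$-perturbation of the Weber equation
\begin{equation}\label{weber}
\ddot y-t\dot y+2y=0.
\end{equation}
This equation is reversible under $t\mapsto-t$, and it is solved by the Hermite polynomial $H(t)=t^2-1$.

\begin{lemma}\label{inner}
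The solutions $\eta_\pm$ extend to $z=1$. As $\e\to0$, $y_\pm\to v_\pm H$ in $C^1$ on compact subsets of $\{\pm t\ge0\}$, uniformly in $v_\pm\in I$. For $|x|\le\frac12$,
\[
|y_\pm|\le C(1+t^2),\qquad|\dot y_\pm|\le C(1+|t|),\qquad|b|\le C\e.
\]
\end{lemma}
\begin{proof}
For $|t|\ge T$ the bounds follow from Lemma~\ref{outer}. In particular, the data at $t=\pm T$ are bounded. Since \eqref{weber} is linear, regular perturbation theory gives the extension and the bounds for $|t|\le T$.

Take any sequence with $\e\to0$ and $v_\pm\to\bar v$. A subsequence of $y_\pm$ converges locally in $C^1$ to a solution $y$ of \eqref{weber} on the half-line. By \eqref{outerest}, $|y-\bar vt^2|\le C$ for $|t|\ge T$. Lemma~\ref{hermite} gives $y=\bar vH$. This proves the uniform convergence.
\end{proof}

\subsection{The Melnikov function}
We have $\mathcal L1=2m$, $\mathcal Lz=(m+1)z+k+1$ and $\mathcal Lz^2=6z^2+2(k+3)z$. Consequently,
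\[
P(z):=z^2-\frac{2(k+3)}{m-5}z+\frac{(k+1)(k+3)}{(m-3)(m-5)}\qquad\text{satisfies}\qquad\mathcal LP=6P.
\]
The eigenvalue $6$, compared with the size $m$ of $\mathcal L$, measures the distance from resonance. Since $P(1)=-4\e+\mathcal O(\e^2)$ and $P'(1)=\mathcal O(\e)$,
\begin{equation}\label{PH}
P=4\e\big(H(t)+\mathcal O(\sqrt\e(1+|t|))\big).
\end{equation}
We measure the splitting of the two families by $W_\pm:=(P\eta_\pm'-P'\eta_\pm)(1)$.

\begin{lemma}\label{melnikov}
Uniformly in $v_\pm\in I$, we have $W_\pm=\mp16\e^{5/2}(D(v_\pm)+o(1))$, where
\[
D(v):=\int_0^\infty e^{-t^2/2}H\,\big(v^2\dot H^2-3vH\big)\,dt=\sqrt{2\pi}\,v(4v-3).
\]
\end{lemma}
\begin{proof}
Let $\varrho=z^{(k+1)/2}\big(\frac{1+z}2\big)^{-(m+k)/2}$. From \eqref{LN} and $\mathcal LP=6P$ we obtain
\begin{equation}\label{green}
\big(\varrho\,(P\eta'-P'\eta)\big)'=\frac{\varrho P}{2z(1+z)}(\mathcal N-6\eta).
\end{equation}
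We can write
\[
\varrho=\Big(1-\frac{x^2}{(1+z)^2}\Big)^{m/2}z^{(j+1)/2}\Big(\frac2{1+z}\Big)^{j/2}.
\]
So $\varrho(1)=1$, $\varrho\to e^{-t^2/2}$ locally uniformly in $t$, and $\varrho\le Ce^{-t^2/4}$ for $|x|\le\frac12$.

Integrate \eqref{green} over $[\frac12,1]$ for $\eta_-$ and over $[1,\frac32]$ for $\eta_+$. The boundary terms at $\frac12$ and $\frac32$ are exponentially small. By Lemma~\ref{inner}, the function $(\mathcal N-6\eta_\pm)/(8\e)$ is bounded by $C(1+t^2)$ and converges to $v_\pm^2\dot H^2-3v_\pm H$. By \eqref{PH} and dominated convergence, the integral equals
\[
16\e^{5/2}\Big(\int_{\pm t\ge0}e^{-t^2/2}H\big(v_\pm^2\dot H^2-3v_\pm H\big)\,dt+o(1)\Big).
\]
The integrand is even, so both half-lines give the same function $D$. Its value follows from the product rule and the integrals in Lemma~\ref{hermite}.
\end{proof}

The root $v=0$ of $D$ corresponds to the solution $q=2\e$. The root $v=\frac34$ is the secondary branch of a transcritical bifurcation.

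\begin{theorem}\label{connection}
For all sufficiently large $m$, equation \eqref{profile} has a solution $q$, analytic on an interval $[0,z_1]$, with $0<q<1$ on $[0,z_1)$, $q(z_1)=1$, and $q'>0$ on $[2,z_1]$. Uniformly on $[0,z_1]$,
\begin{equation}\label{est}
\begin{gathered}
q=2\e\big(1+\tfrac34x^2\big)(1+o(1)),\\
|\eta'|\le C(1+z),\qquad|b|\le Cq,\qquad c\le E\le C.
\end{gathered}
\end{equation}
\end{theorem}
\begin{proof}
The map
\[
(v_-,v_+)\mapsto\Big(\frac{\eta_-(1)-\eta_+(1)}{4\e},\ \frac{W_--W_+}{16\e^{5/2}}\Big)
\]
is continuous on $I^2$. By Lemmas~\ref{inner} and \ref{melnikov}, it converges uniformly to $(v_+-v_-,\,D(v_-)+D(v_+))$. The only zero of this limit in $I^2$ is $(\frac34,\frac34)$, and it is nondegenerate. By degree theory the map has a zero for small $\e$, and this zero tends to $(\frac34,\frac34)$.

Since $P(1)\ne0$, the corresponding $\eta_-$ and $\eta_+$ have the same value and derivative at $z=1$. They therefore form a single solution. The estimates follow from Lemmas~\ref{outer} and \ref{inner}.
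\end{proof}

\section{Application of Theorem~\ref{connection} to minimal cones: Proof of Theorem~\ref{main} (1)}\label{sec:min}

Let $\Gamma$ be the curve $\cos^22\theta=q(\sinh^2s)$ in the fundamental domain, with $q$ from Theorem~\ref{connection}, and put $\Sigma=G\cdot\Gamma$. This set is compact and connected. Extend $q$ analytically to a neighborhood of $[0,z_1]$; beyond $z_1$ we have $q>1$. In a neighborhood of $\Sigma$, it is then the zero set of the analytic function
\[
f=|X_1^2+\dots+X_l^2|^2/|X|^4-q(z).
\]
On $\Sigma$ we have $|\nabla f|^2=16(1+z)qE>0$. Hence $\Sigma$ is a smooth embedded hypersurface. It is minimal on a dense subset by \eqref{profile}, and so everywhere. Formula \eqref{quartic} is the first line of \eqref{est}.

\begin{lemma}\label{geometry}
For $m$ large, the following holds:
\begin{enumerate}
\item The second fundamental form of $\Sigma$ satisfies $|A|\le Cm^{3/4}$.
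\item No nonconstant geodesic of $S^{N-1}$ of length at most $16\e$ meets $\Sigma$ orthogonally at both ends.
\end{enumerate}
\end{lemma}

We first deduce the minimizing property and then prove the lemma.

\begin{proof}[Proof of Theorem~\ref{main} (1)]
The normal injectivity radius of a closed embedded hypersurface is the smaller of its focal distance and half the length of the shortest geodesic that is normal to it at both ends. By Lemma~\ref{geometry}, it is at least $\min(cm^{-3/4},8\e)\ge8/(N-1)$. Also $|A|\le(N-1)/20$ for $m$ large. Lemma~\ref{lawlor} therefore applies with $n=N-1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{geometry}]
Let $\alpha$ be the angle between $\Gamma$ and the $s$-axis, so that $\partial_n=\cosh s\,(-\sin\alpha\,\partial_s+\cos\alpha\,\partial_\theta)$. Since $\tan^2\alpha=z(1+z)q'^2/(4q(1-q))$, the estimates \eqref{est} give
\begin{equation}\label{angles}
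\cos^2\alpha=\frac{1-q}E,\qquad\sin^2\alpha\le C\e z(1+z),\qquad\cosh s=\sqrt{1+z}\le Cm^{1/4}.
\end{equation}

Regarding (1), we estimate $|\partial_n\log\lambda|$ for each $\lambda$ in \eqref{roots}.
\begin{itemize}
\item For $\lambda=a_3$ it equals $|\sin\alpha|/\sqrt z\le C$.
\item For $\lambda=a_1,a_2,a_1+a_2$ it is at most $\cosh s\,(1+\cos\alpha\cot\theta)$. Since $\cot\theta\le2/\sqrt{1-q}$, this is at most $Cm^{1/4}$.
\item For $\lambda=a_1-a_2$, which has multiplicity one, it is at most $\cosh s\,(1+2/\sqrt q)\le Cm^{1/2}$.
\end{itemize}
By minimality, $|\kappa|=\cosh s\cos\alpha\,|(U-\tanh s)\theta_s-V|$. Multiplying the expression inside the modulus by $q_\theta$ gives $2(B-zq')=4(b-\e j\eta')$. Hence
\begin{equation}\label{kappa}
|\kappa|=\sqrt{\frac{1+z}{qE}}\;|b-\e j\eta'|\le C\sqrt{(1+z)q}\le Cm^{1/4}.
\end{equation}
Summing the squares with multiplicities gives $|A|^2\le Cm^{3/2}$.

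Regarding (2), suppose that such a geodesic exists. Using $G$, we may assume that it starts on $\Gamma$. It then lies in $S^2$, because $\nabla f$ is tangent to $S^2$. On $\Gamma$ we have $a_1-a_2\ge c\sqrt{q/(1+z)}\ge c\sqrt\e$, so the geodesic stays in the lune $|\theta|<\pi/4$. In this lune, $\Sigma\cap S^2$ is a smooth closed curve $\hat\Gamma$, made up of $\Gamma$ and its images under $s\mapsto-s$ and $\theta\mapsto-\theta$.

We claim that two points of $\hat\Gamma$ at small distance $\ell$ in the flat metric $ds^2+d\theta^2$ are joined by an arc of $\hat\Gamma$ of flat length at most $4\ell$. On $\Gamma$ we have $|\theta_s|\le1$ for $z\le2$ by \eqref{angles}, and $\theta_s<0$ for $z\ge2$. So $\theta_s\le1$ throughout, and an arc of $\Gamma$ has length at most $3|\Delta s|+|\Delta\theta|$. This proves the claim for two points on the same copy of $\Gamma$.

Otherwise, both points are within $\ell$ of the same mirror, $s=0$ or $\theta=0$. By \eqref{angles}, in a strip of fixed width about either mirror, $\hat\Gamma$ consists of two well separated arcs, each making an angle of at least $\pi/4$ with the mirror. The claim follows in this case too.

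By \eqref{angles}, our geodesic has flat length $\mathcal O(\e^{3/4})$. On this scale the conformal factor $\cosh s$ varies by a factor $1+o(1)$. By the claim, the endpoints are joined by an arc of $\hat\Gamma$ of spherical length $\mathcal O(\e)$. By \eqref{kappa}, this arc makes an angle $\mathcal O(\e^{3/4})$ with its chord. The chord is our geodesic, which was assumed to be normal. This is a contradiction.
\end{proof}

\section{The connection in the complex plane: Proof of Theorem~\ref{main} (2)}\label{sec:complex}

The point $z=-1$ corresponds to the complex quadric $|X|^2+|Y|^2=0$, which lies at infinity of the complexified sphere. Let $q$ be a germ of a solution of \eqref{profile}. We call $q_0\in\C\setminus\{0,1\}$ a \emph{limit value} of $q$ if some analytic continuation of $q$ to a real interval $(-1,-1+\delta)$ tends to $q_0$, with bounded derivative, as $z\to-1$.

\begin{lemma}\label{few}
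For $m>20$, an algebraic solution of \eqref{profile} has at most $4m+5$ limit values.
\end{lemma}

\begin{lemma}\label{many}
The solution in Theorem~\ref{connection} has at least $cm^2$ limit values.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main} (2)]
If an analytic germ at the vertex vanishes on $\mathbf C$, then so does each homogeneous term of its Taylor series. So suppose that a nonzero homogeneous polynomial vanishes on $\mathbf C$. After composing it with an element of $G$, we may assume that it does not vanish identically on $S^2$. Then $a_2/a_1$ and $a_3/a_1$ are algebraically dependent along $\Gamma$. Since $z$ and $q$ are rational functions of these two ratios, $q(z)$ is an algebraic function. For $m$ large, this contradicts Lemmas~\ref{few} and \ref{many}.
\end{proof}

\subsection{The obstruction at infinity}
The number $\nu:=(m+k)/2\le m+1$ is an integer. This is where we use that $N$ is odd. The polynomial $\mathcal P$ below is the form that the obstruction of \cite{GW} takes for \eqref{profile}.

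\begin{proof}[Proof of Lemma~\ref{few}]
With $\xi=1+z$, equation \eqref{profile} reads
\begin{equation}\label{atinfty}
\xi q''=\frac{(2\nu-(m-1)\xi)q'+2mq-4}{2(1-\xi)}+\frac{\xi q'^2}{2q(1-q)}\Big(1-2q+\frac B4\Big).
\end{equation}
Thus
\begin{equation}\label{fuchs}
\xi q''-\nu q'=mq-2+\xi\Psi(\xi,q,q'),
\end{equation}
where $\Psi$ is analytic for $|\xi|<1$ and $q\ne0,1$.

A branch of an algebraic solution with limit value $q_0$ has a convergent Puiseux series in $\xi$. Since $q'$ is bounded, no exponent lies in $(0,1)$. If $p>1$ were the smallest non-integer exponent, the terms $\xi^{p-1}$ in \eqref{fuchs} would give $p=\nu+1$, which is an integer. Hence $q=\sum q_i\xi^i$ is a power series, and
\[
(i+1)(i-\nu)q_{i+1}=F_i(q_0,\dots,q_i),
\]
where $F_i$ is the coefficient of $\xi^i$ on the right of \eqref{fuchs}. The equations with $i<\nu$ determine $q_1,\dots,q_\nu$ as rational functions of $q_0$. The equation with $i=\nu$ then says that
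\[
\mathcal P(q_0):=\Delta^\nu F_\nu=0,\qquad\text{where }\Delta:=q_0(1-q_0).
\]
It remains to show that $\mathcal P$ is a nonzero polynomial of degree at most $4\nu+1$.

Substitute $\xi=\Delta\sigma$ and $q=q_0+\Delta h(\sigma)$, with $h(0)=0$. Then
\[
q'=h_\sigma,\qquad\xi q''=\sigma h_{\sigma\sigma},\qquad\frac\xi{q(1-q)}=\frac\sigma{1+(1-2q_0)h-\Delta h^2}.
\]
So the right side of \eqref{fuchs} is a power series in $(\sigma,h,h_\sigma)$ whose coefficients are polynomials in $q_0$. Give $q_0,\sigma,h,h_\sigma$ the weights $1,-4,-3,1$, respectively. Then $\xi$, $q$, $B$ and $\xi/(q(1-q))$ have weights at most $-2$, $1$, $1$ and $-4$. By \eqref{atinfty}, every monomial on the right of \eqref{fuchs} has weight at most $1$. By induction on $i\le\nu$, its $\sigma^i$-coefficient $\Delta^iF_i$ is a polynomial in $q_0$ of degree at most $4i+1$.

Finally, suppose that $\mathcal P\equiv0$. Then $\sum_{i\le\nu}q_i\xi^i$ solves \eqref{profile} modulo $\xi^{\nu+1}$ for every $q_0\ne0,1$. For $q_0=2\e$ it is the constant solution. Differentiating with respect to $q_0$ at this point gives a polynomial $e=\sum_{i\le\nu}e_i\xi^i$, with $e_0=1$, such that
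\[
\mathcal Le=2\xi(\xi-1)e''+(2\nu-(m-1)\xi)e'+2me\equiv0\pmod{\xi^{\nu+1}}.
\]
Therefore, for $0\le i\le\nu$,
\[
2(i+1)(i-\nu)e_{i+1}=\chi_ie_i,\qquad\chi_i:=(i-2)(2i+3-m)+6.
\]
If $\chi_i=0$, then $i-2$ divides $6$ and $m=2i+3+6/(i-2)\le20$. So for $m>20$ all $\chi_i$ are nonzero, and hence so are $e_0,\dots,e_\nu$. The equation for $i=\nu$ reads $0=\chi_\nu e_\nu$, a contradiction.
\end{proof}

\subsection{Winding around two poles}
We now consider \eqref{vb} for complex $z$, and put $b=\e\beta$. The function $R=R(z,v,b,\e)$ is holomorphic near $\Omega\times\{(0,0)\}$, where
\[
\Omega=\{(z,v)\in\C^2:x\ne0,\ 1+vx^2\ne0\}.
\]
Its value at $b=\e=0$ is
\[
R_0(z,v)=2v(1+j+z)x+\frac{4vz(1+z)}{1+vx^2}.
\]
We introduce a complex time $w$ by
\[
\Lambda(z):=\frac{4z}{(1+z)^2}=-e^{-2w}.
\]
Then \eqref{vb} becomes
\begin{equation}\label{complex}
z_w=\frac{2z(1+z)}x,\qquad v_w=\frac{\e\beta z_w}{x^3},\qquad\beta_w=m\big(\beta-R(z,v,\e\beta,\e)\big).
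\end{equation}
The fast variable $\beta$ is contracted when $\operatorname{Re}w$ decreases, that is, when $|\Lambda|$ increases.

\begin{proof}[Proof of Lemma~\ref{many}]
We proceed in four steps.

\textbf{Step (a).} We show that a very slow decrease of $\operatorname{Re}w$ suffices to control $\beta$. Let $R_b$ and $R_\e$ denote the partial derivatives of $R$ at $b=\e=0$, and put
\[
R_1=R_bR_0+R_\e+z_w\partial_zR_0,\qquad\gamma=\beta-R_0-\e R_1.
\]
While $\gamma$ is bounded and $(z,v)$ lies in a fixed compact set $\mathcal K\subset\Omega$, Taylor expansion of \eqref{complex} gives
\[
\gamma_w=(m-R_b)\gamma+\mathcal O(\e).
\]
Let $M=1+\max_{\mathcal K}|R_b|$. We call a unit speed path $w(\sigma)$ \emph{admissible} for $\mathcal K$ if $\operatorname{Re}(dw/d\sigma)\le-M\e$. Along such a path,
\begin{equation}\label{damping}
\frac{d|\gamma|}{d\sigma}\le\Big(m\operatorname{Re}\frac{dw}{d\sigma}+M-1\Big)|\gamma|+C\e\le-|\gamma|+C\e.
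\end{equation}
Suppose that $\gamma=\mathcal O(\e)$ initially. Then, regardless of the length of the path, the solution exists and satisfies $\gamma=\mathcal O(\e)$ for as long as $(z,v)\in\mathcal K$. In that case
\begin{equation}\label{drift}
\frac{dv}{dz}=\e g(z,v)+\mathcal O(\e^2),\qquad g:=\frac{R_0}{x^3}.
\end{equation}

\textbf{Step (b).} We locate the poles of $g$. The map
\[
z(u)=-\big(\sqrt{1+u^2}-u\big)^2
\]
satisfies $\Lambda=-u^{-2}$ and $z(-u)=1/z(u)$. Since the fibres of $\Lambda$ are the pairs $\{z,1/z\}$, it maps the unit disc biholomorphically onto $\{1<|\Lambda|\le\infty\}$. This domain does not contain $z=0$ or $z=1$, and in it we can take $u=e^w$. The segment $0\le u<1$ is mapped into $[-1,0)$, with $z(0)=-1$.

For $v$ near $\frac34$, the poles of $g$ other than $z=1$ are $z_\pm=1\pm i/\sqrt v$. They are not real. At $v=\frac34$ we have $|\Lambda(z_\pm)|=\sqrt{21}/4>\frac{11}{10}$, so they correspond to points $u_\pm(v)$ of the disc. The residues of $g\,dz$ at these poles are
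\[
r_\pm(v)=2v^2z_\pm(1+z_\pm)=4v^2-2v\pm6iv^{3/2}.
\]
In particular, $r_\pm(\frac34)=\frac34(1\pm3\sqrt3\,i)$. Differentiation gives
\[
\frac{d}{dv}\log\Lambda(z_\pm(v))=-\frac1{r_\pm}.
\]
Let $\phi_1^\tau$ and $\phi_2^\tau$ be the flows, for real $\tau$, of
\[
\frac{dv}{d\tau}=2\pi i\,(r_++r_-)\qquad\text{and}\qquad\frac{dv}{d\tau}=2\pi i\,r_-,
\]
respectively. Near $v=\frac34$ these two vector fields are linearly independent over $\R$. Along $\phi_1$ we have
\[
\frac d{d\tau}\log|\Lambda(z_\pm)|=2\pi\operatorname{Im}\frac{r_\mp}{r_\pm}.
\]
At $v=\frac34$ this is negative for $z_+$ and positive for $z_-$. Hence
\begin{equation}\label{split}
|u_-(v)|<|u_+(v)|\qquad\text{for }v=\phi_1^\tau(\tfrac34)\text{ and small }\tau>0.
\end{equation}

\textbf{Step (c).} We continue the solution and wind around both poles. Put $\rho_1=(10/11)^{1/2}$. Fix a small closed disc $\mathcal V_1$ about $\frac34$ and a number $\rho_1'<\rho_1$ such that $|u_\pm|<\rho_1'$ on $\mathcal V_1$.

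We start at $z=\frac12$, where $\Lambda=\frac89$. By \eqref{est}, $v=\frac34+o(1)$ and $\beta=\mathcal O(1)$ there. Follow the lift of the path $\Lambda=\frac89e^{(1+i)\sigma}$, $\sigma\ge0$, until $|\Lambda|=\frac{11}{10}$. This fixed path avoids $z=0,\pm1,\infty$ and $z_\pm$. When it is parametrized with unit speed in $w$, the real part of its velocity is $-1/\sqrt2$. By \eqref{damping}, we arrive at $|u|=\rho_1$ with $\gamma=\mathcal O(\e)$, while $v$ changes by $\mathcal O(\e)$.

Next, let $M_1$ be the constant of step (a) for the set $\{\rho_1'\le|u|\le\rho_1\}\times\mathcal V_1$. We follow the admissible spiral
\begin{equation}\label{spiral}
\frac{dw}{d\sigma}=-M_1\e+i\sqrt{1-M_1^2\e^2}.
\end{equation}
Let $v_0=\frac34+o(1)$ be the value of $v$ when the spiral first meets the positive real $u$-axis. During each further turn, both $\log|u|$ and $v$ change by $\mathcal O(\e)$. So \eqref{drift} and the residue theorem show that the increment of $v$ in one turn is
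\[
2\pi i\e\,(r_+(v)+r_-(v))+\mathcal O(\e^2).
\]
This is Euler's scheme for $\phi_1$, with step $\e$ and local error $\mathcal O(\e^2)$.

Fix $\tau_*>0$ so small that $2\tau_*m+1$ turns stay in the annulus, and that $\phi_1^\tau(\frac34)$ is interior to $\mathcal V_1$ for $0\le\tau\le2\tau_*$. We also require that, at $v_*:=\phi_1^{\tau_*}(\frac34)$, the inequality \eqref{split} holds and the two vector fields are independent. By the discrete Gronwall inequality, $v$ stays in $\mathcal V_1$, and after $n_1\le2\tau_*m$ turns we have
\[
v=\phi_1^{\e n_1}(v_0)+\mathcal O(\e).
\]

\textbf{Step (d).} We now wind around one pole only. By \eqref{split}, there are a closed disc $\mathcal V_2\subset\mathcal V_1$ about $v_*$ and radii $\rho_2',\rho_2$ such that
\[
|u_-|<\rho_2'<\rho_2<|u_+|\qquad\text{on }\mathcal V_2.
\]
Let $M_2$ be the constant of step (a) for $\{\rho_2'\le|u|\le\rho_2\}\times\mathcal V_2$. Fix $\delta\in(0,\tau_*)$ so small that the following holds for all small $\e$:
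\begin{itemize}
\item The spiral \eqref{spiral}, with $M_2$ in place of $M_1$ and starting at $u=\rho_2$, stays in this annulus for $\delta m$ turns.
\item The map $\Theta(\tau_1,\tau_2)=\phi_2^{\tau_2}\phi_1^{\tau_1}(v_0)$ embeds the square $Q=[\tau_*,\tau_*+\delta]\times[0,\delta]$ into a fixed compact subset of the interior of $\mathcal V_2$, and its Jacobian is bounded away from zero.
\end{itemize}

Take integers $n_1,n_2$ with $(\e n_1,\e n_2)\in Q$. After the $n_1$ turns of step (c), we move inwards along the positive real $u$-axis to $\rho_2$. We then make $n_2$ turns of the second spiral. Finally, we move along the positive real axis to $u=0$.

The two real segments are admissible, avoid the poles, and have bounded length in $z$. So each changes $v$ by $\mathcal O(\e)$. The second spiral encloses only $u_-$, and the argument of step (c) applies with $\phi_2$ in place of $\phi_1$. Therefore $\beta$ remains bounded, and as $z\to-1$ the function $v$ converges to a limit
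\[
v_{n_1,n_2}=\Theta(\e n_1,\e n_2)+\mathcal O(\e).
\]
Since $q=2\e(1+vx^2)$ and $q'=2\e(2vx+\e\beta/x)$, the number $2\e(1+4v_{n_1,n_2})$ is a limit value.

The discs of radius $C\e$ about the points $v_{n_1,n_2}$ cover $\Theta(Q)$, whose area is bounded below. Hence at least $c\e^{-2}$ of these points are distinct.
\end{proof}

\begin{remark}
The residue of $g\,dz$ at $z=1$ is $2v(3-4v)$, which gives an independent check on the root of $D$. The position of this root matters. For real $v>0$, the condition $|\Lambda(z_\pm)|>1$ in step (b) is equivalent to $v>\frac18$.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

We have shown that an area-minimizing hypercone with an isolated singularity need not be algebraic, even when it is asymptotically described by a quartic as in \eqref{quartic}. The closed form of the Melnikov function had two roles. It produced the cone, and it fixed the position of the two complex poles whose residues rule out a polynomial equation of any degree.

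Our argument does not give an explicit threshold for $N$, and it says nothing about embedded minimal surfaces in $S^3$. For even $N$, Sections~\ref{sec:melnikov} and \ref{sec:min} go through with $j\in\{1,3\}$ after enlarging the constant $L$. But $\nu$ is then a half-integer and the obstruction in Lemma~\ref{few} disappears. We expect these cones to be non-algebraic too, but we have not proved it.

\appendix

\section{The Weber equation and its Hermite solution}

\begin{lemma}\label{hermite}
Let $H=t^2-1$. Every solution of \eqref{weber} with polynomial growth on a half-line is a multiple of $H$. Furthermore,
\[
\dot H^2=4H+4,\qquad\int_0^\infty e^{-t^2/2}H\,dt=0,\qquad\int_0^\infty e^{-t^2/2}H^2\,dt=\sqrt{2\pi}.
\]
\end{lemma}
\begin{proof}
For any solution $y$, the Wronskian formula shows that $\frac d{dt}(y/H)$ is a constant multiple of $e^{t^2/2}/H^2$. Polynomial growth forces the constant to vanish. The integrals follow from the Gaussian moments $1,1,3$ of orders $0,2,4$.
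\end{proof}

\section{A version of Lawlor's criterion}

The following is a non-sharp case of the criterion in \cite{Lawlor}.

\begin{lemma}\label{lawlor}
Let $n\ge100$, and let $\Sigma\subset S^n$ be a closed, connected, embedded minimal hypersurface with $|A|\le n/20$ and normal injectivity radius at least $8/n$. Then the cone over $\Sigma$ is area-minimizing.
\end{lemma}
\begin{proof}
Let $\rho$ be the radial coordinate in $\R^{n+1}$. Near $\Sigma$, let $\tau$ be the signed spherical distance to $\Sigma$ and let $\Pi$ be the nearest point projection, both extended to be constant along rays. Put $\varphi(\tau)=\max(0,1-n^2\tau^2/16)$. The form
\[
\psi=n^{-1}\rho^n\varphi(\tau)\,\Pi^*\mathrm{vol}_\Sigma,
\]
extended by zero, is Lipschitz on $\R^{n+1}$. Its differential restricts to the volume form of the cone. For $|\tau|<4/n$,
\[
|d\psi|^2=\frac{\varphi^2+n^{-2}\varphi_\tau^2}{J^2},\qquad J=\prod_{i=1}^{n-1}(\cos\tau-\kappa_i\sin\tau),
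\]
where $\kappa_i$ are the principal curvatures of $\Sigma$. The numerator is at most $1-\frac3{64}n^2\tau^2$. Since $\sum\kappa_i=0$ and $\log(1-a)\ge-a-a^2$ for $|a|\le\frac12$, we have $\log J\ge-(n+2|A|^2)\tau^2$. Hence
\[
J^2\ge1-\Big(2n+\frac{n^2}{100}\Big)\tau^2\ge1-\frac3{64}n^2\tau^2,
\]
and $|d\psi|\le1$ almost everywhere.

The mollifications of $d\psi$ are therefore exact forms of comass at most $1$. They converge to $d\psi$ at every point of the cone other than the vertex. By Stokes' theorem and dominated convergence, the part of the cone in any ball has no more mass than any integral current with the same boundary.
\end{proof}

\end{document}
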